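\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\tp}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\dt}{\delta}
\newcommand{\ord}{\mathrm{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

\title{Contravariant forms and $b$-functions of Schubert divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

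\begin{abstract}
The Bernstein--Sato ideals of the Schubert divisors in a flag variety $G/P$ are principal, for every semi-simple group $G$ and every parabolic subgroup $P$. We identify their generators with denominators of singular vectors in tensor products of finite dimensional and parabolic Verma modules, and factorize them explicitly in terms of the root system. This gives the $b$-function of every highest weight matrix coefficient on $G$ and proves Gyoja's conjecture that the $b$-functions decide irreducibility of scalar parabolic Verma modules.
\end{abstract}

{\small \underline{AMS classification codes}: 17B10, 14F10, 14M15.}

\section{Introduction}
Let $f_1,\ldots,f_r$ be the functions on a semi-simple group $G$ that cut out the Schubert divisors of a flag variety $G/P$. Their Bernstein--Sato ideal $\Bc_\chi$, $\chi\in\Z_+^r$, consists of the polynomials $b(\la)$ such that $b(\la)f^\la$ is obtained from $f^{\la+\chi}$ by a differential operator. In this paper, we compute $\Bc_\chi$ for all $G$, $P$ and $\chi$.

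Two extreme cases are classical. For a Borel subgroup, the $b$-function was found by Kashiwara \cite{K}. When $P$ has a commutative unipotent radical, it is the $b$-function of a prehomogeneous vector space, the Cayley identity for the determinant being the prototype. In that case its zeros detect reducibility of scalar parabolic Verma modules. This was observed by Suga \cite{S} and explained through contravariant forms by Wachi \cite{W}. Gyoja \cite{G} conjectured that the $b$-functions of the $f_i$ control irreducibility for an arbitrary $P$, and obtained such a criterion under additional restrictions on the highest weight. To our knowledge, neither the unrestricted criterion nor a formula for $\Bc_\chi$ has been available for general $P$. Bernstein--Sato ideals of several functions need not even be principal \cite{BM}.

Our starting point is the approach of Mudrov \cite{M} to tensor products $V\tp Z$ of highest weight modules. There, singular vectors are built from the inverse contravariant form of $Z$, and the form on them, called the extremal twist, is shown to be inverse to the shifted extremal projector. For parabolic $Z$, poles of the twist signal reducibility of $Z$. We take the singular vector attached to the lowest weight $-\chi$ of $V$ and study its poles with their multiplicities. Its denominator $b_\chi$ belongs to $\Bc_\chi$; for a Borel subgroup this way of producing functional equations goes back to \cite{K}.

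The twist alone does not determine $b_\chi$, because some factors cancel in it. We recover all of them by showing that $b_\chi$ is multiplicative in $\chi$, so that its multiplicities are differences of lengths of Jantzen filtrations. These lengths are read off from Jantzen's determinant \cite{J} by comparing growth rates. To prove that $b_\chi$ generates $\Bc_\chi$, we write the inverse form as an integral of $|f|^{2\la}$ over the compact form of $G$. Its poles then bound every element of $\Bc_\chi$ from below.

The outcome is a product formula for the generator of $\Bc_\chi$ (Theorem \ref{main}) and for the Bernstein--Sato polynomial of each $f^\chi$ (Theorem \ref{single}). As a consequence, we obtain Gyoja's criterion with no restriction on the parabolic subgroup or on the weight (Corollary \ref{irred}).

As an application, we specialize the formula to maximal parabolic subgroups and work it out for $G_2$ and for a $20$-dimensional flag variety of $F_4$.

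\section{Parabolic Verma modules and semi-invariants}
Let $G$ be a simply connected complex semi-simple group with Lie algebra $\g=\g_-\oplus\h\oplus\g_+$. Let $\Rm^+$ be the set of positive roots and $\rho$ their half-sum. Fix an invariant inner product that is positive on the real span of the roots, put $\al^\vee=2\al/(\al,\al)$, and write $s_\al$ for the reflection in $\al$. Denote by $\omega$ the anti-automorphism of $U(\g)$ that is identical on $\h$ and swaps the Chevalley generators $e_{\al}$ and $e_{-\al}$.

Fix a proper standard parabolic subgroup $P$ with Lie algebra $\lf\oplus\uf$, where $\lf$ is the Levi factor, and let $\uf_-$ be the opposite nilradical. Then $\Rm^+=\Rm^+_\lf\sqcup\Rm_\uf$ and $\rho=\rho_\lf+\rho_\uf$. Let $W_\lf$ be the Weyl group of $\lf$ and $w_\lf$ its longest element. The weights orthogonal to $\Rm^+_\lf$ form a subspace $\cf^*\subset\h^*$ containing $\rho_\uf$. It has a basis of fundamental weights $\varpi_1,\ldots,\varpi_r$, and we write $\la=\sum\la_i\varpi_i$. Put $\La^+=\sum\Z_+\varpi_i$. We call $\chi\in\La^+$ regular if all $\chi_i>0$; then $(\chi,\al^\vee)>0$ for all $\al\in\Rm_\uf$.

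We will need the Weyl dimension polynomials of $\lf$ and $\g$,
$$
D(\mu)=\prod_{\bt\in\Rm^+_\lf}\frac{(\mu,\bt^\vee)}{(\rho,\bt^\vee)},\quad \mu\in\h^*,
\qquad
d(\la)=\prod_{\al\in\Rm_\uf}\frac{(\la+\rho,\al^\vee)}{(\rho,\al^\vee)},\quad \la\in\cf^*.
$$
Note that $D$ is invariant under translations by $\cf^*$ and under $-w_\lf$, and that $D(\rho)=1$.

\subsection{Contravariant form and matrix coefficients}
For $\la\in\cf^*$, let $M_\la$ be the $\g$-module induced from the character $\la$ of $\lf\oplus\uf$, with highest vector $1_\la$. We identify it with $\Uc=U(\uf_-)$. The action of $\g_-$ on $\Uc$ is then independent of $\la$. Let $S_\la$ be the contravariant form with respect to $\omega$, normalized by $S_\la(1,1)=1$. It is polynomial in $\la$, and it is non-degenerate if and only if $M_\la$ is irreducible.

We also regard $S_\la$ as a map from $\Uc$ to its graded dual $\Uc^*$. This is a homomorphism from $M_\la$ to the contravariant dual module, in which the action of $\g_+$ on $\Uc^*$ is independent of $\la$.

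\begin{thm}[\cite{J}]\label{det}
Up to a non-zero constant, the determinant of $S_\la$ on the subspace of weight $-\eta$ in $\Uc$ equals
$\prod_{\al\in\Rm_\uf}\prod_{n\geqslant1}\bigl((\la+\rho,\al^\vee)-n\bigr)^{p_{\al,n}(\eta)}$, where
$$
\sum_\eta p_{\al,n}(\eta)e^{-\eta}=\prod_{\bt\in\Rm_\uf}\frac{1}{1-e^{-\bt}}\cdot
\frac{\sum_{w\in W_\lf}(-1)^{\ell(w)}e^{w(\rho-n\al)}}{\sum_{w\in W_\lf}(-1)^{\ell(w)}e^{w\rho}}.
$$
\end{thm}
\noindent
In particular, $S_\la^{-1}$ exists as a rational function of $\la$ on each weight space. We treat it both as a map $\Uc^*\to\Uc$ and as a bilinear form on $\Uc^*$.

For $\chi\in\La^+$, let $V_\chi$ be the irreducible quotient of $M_\chi$ with its contravariant form $\langle\,.\,,.\,\rangle$. To $v\in V_\chi$ we assign a function on $G$ and a functional on $\Uc$:
$$
\phi_v(g)=\langle v,g1_\chi\rangle,\qquad \iota(v)\colon x\mapsto\langle v,x1_\chi\rangle .
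$$
Thus $\iota(v)$ is the Taylor expansion of $\phi_v$ along $\exp\uf_-$. The map $\iota$ is injective and $\g_+$-equivariant, and $\iota(x1_\chi)=S_\chi x$. Define the semi-invariants $f_i(g)=\langle 1_{\varpi_i},g1_{\varpi_i}\rangle$ and write $f^\la=\prod f_i^{\la_i}$. Then $f^\chi=\phi_{1_\chi}$.

\begin{lemma}\label{exhaust}
Let $\chi\in\La^+$, $\mu\in\chi+\La^+$ and $v\in V_\chi$. Then $\phi_vf^{\mu-\chi}=\phi_{\tilde v}$ for some $\tilde v\in V_\mu$ with $\iota(\tilde v)=\iota(v)$. On a given weight space, $S_\mu$ is invertible once all $\mu_i$ are large. Hence the subspaces $\iota(V_\chi)$ increase with $\chi$ and exhaust $\Uc^*$.
\end{lemma}
\begin{proof}
Take for $\tilde v$ the orthogonal projection of $v\tp1_{\mu-\chi}$ to $V_\mu\subset V_\chi\tp V_{\mu-\chi}$, and note that $f_i=1$ on $\exp\uf_-$. The kernel of $M_\mu\to V_\mu$ is generated by the vectors $e_{-\al_i}^{\mu_i+1}1_\mu$, where $\al_i$ is the simple root dual to $\varpi_i$. So it misses a given weight space of $\Uc$ when all $\mu_i$ are large.
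\end{proof}

\subsection{Bernstein--Sato ideals}
Let $\Dc$ be the algebra of algebraic differential operators on $G$. For $\chi\in\La^+$, set
$$
\Bc_\chi=\bigl\{b\in\C[\cf^*] : \ b(\la)f^\la\in\Dc[\la]f^{\la+\chi}\bigr\}.
$$
The Bernstein--Sato polynomial of the single function $f^\chi$ is the monic generator of the ideal of those $b\in\C[s]$ for which $b(s)f^{s\chi}\in\Dc[s]f^{(s+1)\chi}$. The divisors $f_i=0$ are the preimages of the Schubert divisors under the locally trivial fibration $G\to G/P$, so these are invariants of the Schubert divisors.

We map $U(\g)$ to $\Dc$ by $(xF)(g)=\frac{d}{dt}F(e^{t\omega(x)}g)|_{t=0}$ for $x\in\g$. Then $x\phi_v=\phi_{xv}$.

\section{Extremal twist and functional equation}
We regard elements of $V_\chi^*\tp M_\mu$ as linear maps $V_\chi\to M_\mu$. Singular vectors are then the $\g_+$-equivariant maps. As in \cite{M}, they are obtained from the inverse form. Put
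$$
u_\chi(\mu)=S_\mu^{-1}\circ\iota .
$$

\begin{propn}\label{sing}
If $M_\mu$ is irreducible, then $u_\chi(\mu)$ is the only singular vector of weight $\mu-\chi$ in $V_\chi^*\tp M_\mu$ that takes $1_\chi$ to $1_\mu$.
\end{propn}
\begin{proof}
Both $\iota$ and $S_\mu$ commute with $\g_+$, so $u_\chi(\mu)$ has the stated properties. Suppose that $u\neq0$ is a singular vector of this weight, and take $v\in V_\chi$ of maximal weight with $u(v)\neq0$. Then $u(v)$ is singular in $M_\mu$ and hence proportional to $1_\mu$, so $v$ has weight $\chi$. Therefore $u$ is determined by $u(1_\chi)$.
\end{proof}

Let $\dt_\chi(\mu)$ be the least common denominator of the coefficients of $u_\chi(\mu)$. Define
$$
\hat u_\chi=\dt_\chi u_\chi,\qquad b_\chi(\la)=\dt_\chi(\la+\chi).
$$
All identities involving $\dt_\chi$ and $b_\chi$ are understood up to non-zero constant factors. The coefficients of $\hat u_\chi$ are polynomials without a common divisor, so $\hat u_\chi$ vanishes only in codimension at least two. For every $\mu$, the vector $\hat u_\chi(\mu)$ is singular. It is killed by $[\lf,\lf]$, because its weight is in $\cf^*$ and the tensor product is locally finite over $\lf$. Thus it defines a homomorphism $M_{\mu-\chi}\to V_\chi^*\tp M_\mu$.

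\begin{propn}\label{upper}
The polynomial $b_\chi$ belongs to $\Bc_\chi$.
\end{propn}
\begin{proof}
For $v\in V_\chi$, regard $y_v(\mu)=\hat u_\chi(\mu)(v)\in\Uc$ as a differential operator depending polynomially on $\mu$. We claim that
$$
y_v(\mu)f^\mu=\dt_\chi(\mu)\,\phi_vf^{\mu-\chi}.
$$
Let first $\mu\in\chi+\La^+$. The left-hand side is the function assigned to the vector $y_v1_\mu\in V_\mu$, and $\iota(y_v1_\mu)=S_\mu y_v=\dt_\chi(\mu)\iota(v)$. So the equality follows from Lemma \ref{exhaust} and injectivity of $\iota$. After division by $f^\mu$ both sides are polynomial in $\mu$, which proves the claim in general.

Now take dual bases $\{v_a\}$, $\{v^a\}$ of $V_\chi$ and put $\psi_a(g)=\langle1_\chi,g^{-1}v^a\rangle$. Then $\sum_a\psi_a\phi_{v_a}=1$, and $\sum_a\psi_a\,y_{v_a}(\la+\chi)f^{\la+\chi}=b_\chi(\la)f^\la$.
\end{proof}

\begin{propn}\label{mult}
For all $\chi,\chi'\in\La^+$, one has $\dt_{\chi+\chi'}(\mu)=\dt_\chi(\mu)\,\dt_{\chi'}(\mu-\chi)$. Equivalently, $b_{\chi+\chi'}(\la)=b_\chi(\la)\,b_{\chi'}(\la+\chi)$.
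\end{propn}
\begin{proof}
The space $R=\bigoplus_{\chi\in\La^+}V_\chi^*$ is a ring of functions $g\mapsto\xi(g1_\chi)$ on $G$, hence a domain. Let $u$ be the image of the highest vector under the composition
$$
M_{\mu-\chi-\chi'}\to V_{\chi'}^*\tp M_{\mu-\chi}\to V_{\chi'}^*\tp V_\chi^*\tp M_\mu\to V^*_{\chi+\chi'}\tp M_\mu .
$$
Here the first two arrows come from $\hat u_{\chi'}(\mu-\chi)$ and $\hat u_\chi(\mu)$, and the last one is the multiplication in $R$. The vector $u$ is singular and polynomial in $\mu$. Evaluating it at $1_{\chi+\chi'}$ and using Proposition \ref{sing}, we find
$$
u=\dt_\chi(\mu)\,\dt_{\chi'}(\mu-\chi)\,u_{\chi+\chi'}(\mu).
$$

It remains to show that $u$ vanishes only in codimension at least two. Fix $\mu$ such that $\hat u_{\chi'}(\mu-\chi)=\sum\xi_a\tp y_a$ and $\hat u_\chi(\mu)=\sum\zeta_b\tp z_b$ are both non-zero, where $y_a,z_b\in\Uc$. Then $u=\sum\xi_a\cdot y_a(\zeta_b\tp z_b)$, with $y_a$ acting diagonally. In the top degree of the Poincar\'e--Birkhoff--Witt filtration of $\Uc$, only the terms $\xi_a\zeta_b\tp y_az_b$ contribute. So the symbol of $u$ is the product of the symbols of the two vectors in the domain $R\tp S(\uf_-)$, and $u\neq0$.
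\end{proof}

Next we give an integral presentation of the inverse form. Call a vector in $V_\chi$ real if it is a real combination of monomials in the Chevalley generators applied to $1_\chi$. The contravariant form is positive definite on real vectors. Its Hermitian extension is invariant under the standard compact form $K\subset G$. Let $dk$ be the Haar measure of mass one, and write $|f|^{2\la}=\prod|f_i|^{2\la_i}$.

\begin{propn}\label{integral}
For real weight vectors $v,v'\in V_\chi$ and $\mathrm{Re}\,\mu_i>\chi_i$,
$$
S_\mu^{-1}\bigl(\iota(v),\iota(v')\bigr)=d(\mu)\int_K\phi_v\,\overline{\phi_{v'}}\,|f|^{2(\mu-\chi)}\,dk .
$$
\end{propn}
\begin{proof}
Let $\mu\in\La^+$ have large coordinates, and let $\tilde v,\tilde v'\in V_\mu$ be as in Lemma \ref{exhaust}. The left-hand side equals $\langle\tilde v,\tilde v'\rangle$. By Schur orthogonality, this is $\dim V_\mu\int_K\phi_{\tilde v}\overline{\phi_{\tilde v'}}\,dk$, which is the right-hand side.

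Since $|f_i|\leqslant1$ on $K$, the integral is holomorphic and bounded for $\mathrm{Re}\,\mu_i>\chi_i$. After clearing the denominator, the difference of the two sides is a holomorphic function of polynomial growth that vanishes at all large lattice points. It is zero by Carlson's theorem, applied to one variable at a time.
\end{proof}

\begin{corollary}\label{twist}
The contravariant square of $u_\chi(\la+\chi)$ equals
$$
\theta_\chi(\la)=\prod_{\al\in\Rm_\uf}\frac{(\la+\chi+\rho,\al^\vee)}{(\la+\rho,\al^\vee)} .
$$
\end{corollary}
\begin{proof}
The square is $\sum_aS^{-1}_{\la+\chi}\bigl(\iota(v_a),\iota(v_a)\bigr)$, summed over a real orthonormal weight basis of $V_\chi$. As $\sum_a|\phi_{v_a}|^2=1$ on $K$, it equals $d(\la+\chi)\int_K|f|^{2\la}dk$. The last integral is $1/d(\la)$, by Proposition \ref{integral} for the trivial module.
\end{proof}
\noindent
In the terminology of \cite{M}, $\theta_\chi$ is the extremal twist on the lowest vector of $V_\chi^*$, and the product is the root factorization of the inverse shifted extremal projector at $q=1$.

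\subsection{On poles of the inverse form}
By a resonance hyperplane we mean a subset $H\subset\cf^*$ given by an equation $(\la+\rho,\al^\vee)=n$ with $\al\in\Rm_\uf$ and $n\in\Z$. Let $\ell_H$ be an affine linear function defining $H$. Denote by $\Rm_H$ the set of all $\al\in\Rm_\uf$ such that $(\la+\rho,\al^\vee)$ takes a constant integer value $n_\al$ on $H$. The coroots of $\Rm_H$ restrict to $\cf^*$ as positive multiples of one another. Translation by $\chi\in\La^+$ permutes resonance hyperplanes, and $\Rm_{H+\chi}=\Rm_H$.

By Theorem \ref{det}, all poles of $S_\la^{-1}$ lie on resonance hyperplanes. Let $m(H)$ be the supremum of the orders of these poles along $H$, taken over all matrix entries in all weight spaces.

\begin{propn}\label{depth}
For every resonance hyperplane,
\begin{equation}\label{m}
m(H)=\sum_{\al\in\Rm_H,\ n_\al>0}D(\rho-n_\al\al).
\end{equation}
If $\chi$ is regular, then the maximal order of a pole of $s\mapsto S_{s\chi}^{-1}$ at $s_0\in\C$ equals $\sum_{H\ni s_0\chi}m(H)$.
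\end{propn}
\begin{proof}
Let $A$ be the local ring of $\cf^*$ along $H$, and $\Bbbk$ its residue field. The $i$-th term $M^i$ of the Jantzen filtration is the image in $\Uc\tp\Bbbk$ of
$$
\{x\in\Uc\tp A : \ Sx\in\ell_H^i\,\Uc^*\tp A\}.
$$
It is a $\g$-submodule. The Smith normal form of $S$ shows that $m(H)$ is the number of $i\geqslant1$ with $M^i\neq0$. It also shows that on each weight space $\ord_H\det S=\sum_{i\geqslant1}\dim M^i$.

Let $\deg\eta$ be the sum of the coefficients of $\eta$ at the simple roots outside $\lf$, and give the weight $-\eta$ the degree $\deg\eta$. Let $h(t)$ and $h_i(t)$ be the Hilbert series of $\Uc$ and $M^i$; they converge for $0<t<1$. Theorem \ref{det} and the Weyl dimension formula give
$$
\sum_{i\geqslant1}\frac{h_i(t)}{h(t)}=\sum_{\al\in\Rm_H,\ n_\al>0}D(\rho-n_\al\al)\,t^{n_\al\deg\al}.
$$
If $M^i\neq0$, it contains $(\Uc\tp\Bbbk)y$ for a homogeneous $y\neq0$ of some degree $k$. Since $\Uc\tp\Bbbk$ is a domain, $t^kh(t)\leqslant h_i(t)\leqslant h(t)$. So each non-zero $M^i$ contributes $1$ to the left-hand side as $t\to1$. Therefore their number is finite and given by (\ref{m}).

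For the second statement, repeat the argument over the local ring of $\C[s]$ at $s_0$. The line $\C\chi$ is transversal to all resonance hyperplanes, so the right-hand side is now summed over those that contain $s_0\chi$.
\end{proof}

\begin{corollary}\label{order}
For every $\chi\in\La^+$, one has $b_\chi=\prod_H\ell_H^{\,m(H+\chi)-m(H)}$.
\end{corollary}
\begin{proof}
By Lemma \ref{exhaust} and finiteness of $m(H)$, we have $\ord_H\dt_{\chi'}=m(H)$ once all $\chi'_i$ are large. For such $\chi'$, Proposition \ref{mult} turns into $m(H)=\ord_H\dt_\chi+m(H-\chi)$. Now replace $H$ with $H+\chi$.
\end{proof}

The sum (\ref{m}) has many cancellations, which we now remove. Call $H$ \emph{positive} if the constant $(\la+\rho_\uf,\al^\vee)$, where $\la\in H$ and $\al\in\Rm_H$, is positive. Put
\begin{equation}\label{az}
a(H)=\sum_{\al\in\Rm_H}D(s_\al\rho_\lf),\qquad z(H)=\#\{\al\in\Rm_H : \ n_\al=0\}.
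\end{equation}
The following is a standard estimate with the Casimir element, cf. \cite{V}.

\begin{lemma}\label{casimir}
If $m(H)>0$, then $H$ is positive.
\end{lemma}
\begin{proof}
For every $\la\in H$ the module $M_\la$ is reducible, so it has a singular vector of weight $\la-\eta$, where $\eta\neq0$ is a sum of roots from $\Rm_\uf$. The weight $-\eta$ is $\lf$-dominant. Comparison of the Casimir eigenvalues gives
$$
2(\la+\rho_\uf,\eta)=(\eta,\eta)-2(\rho_\lf,\eta)>0 .
$$
There are countably many $\eta$, so for one of them this holds on all of $H$. Then the restrictions of $\eta$ and of $\al^\vee$, $\al\in\Rm_H$, to $\cf^*$ are proportional. The ratio is positive because both are positive at a regular $\chi$.
\end{proof}

\begin{propn}\label{closed}
If $H$ is positive, then $m(H)=a(H)-z(H)$. Otherwise $m(H)=0$.
\end{propn}
\begin{proof}
Consider the polynomial $F(\la)=\sum_{\al\in\Rm_H}D\bigl(s_\al(\la+\rho)\bigr)$ on $\cf^*$. Since
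$$
D\bigl(s_\al(\la+\rho)\bigr)=D\bigl(\rho-(\la+\rho,\al^\vee)\al\bigr),
$$
it is a polynomial in $\ell_H$. Take a regular $\chi$. For large $n$, the value of $F$ on $H+n\chi$ is $m(H+n\chi)$, by (\ref{m}). These values stabilize by Corollary \ref{order}, since $b_\chi$ has finitely many factors. So $F$ is constant and equals $F(-\rho_\uf)=a(H)$.

Let $H^*$ be the image of $H$ under $\la\mapsto\la^*=-\la-2\rho_\uf$. We have $\la^*+\rho=-w_\lf(\la+\rho)$, and $w_\lf$ permutes $\Rm_\uf$. Hence $\al\mapsto w_\lf\al$ is a bijection $\Rm_H\to\Rm_{H^*}$ that changes the sign of $n_\al$. It preserves the summands of $F$, because $D$ is invariant under $-w_\lf$. Splitting the sum $F|_H$ according to the sign of $n_\al$, we get
$$
a(H)=m(H)+z(H)+m(H^*).
$$
If $H$ is positive, then $H^*$ is not. Both statements now follow from Lemma \ref{casimir}.
\end{proof}

Note that $a(H+\chi)=a(H)$. So along a positive hyperplane, $b_\chi$ vanishes to order $z(H)-z(H+\chi)$, which is exactly the order of the pole of the extremal twist $\theta_\chi$. Along the other hyperplanes, the two orders may differ.

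\section{Bernstein--Sato ideals and irreducibility}
In this section we show that $b_\chi$ generates $\Bc_\chi$. For a resonance hyperplane $H$, put
$$
e_\chi(H)=\min\{\ord_Hb : \ b\in\Bc_\chi\}.
$$
By Proposition \ref{upper}, $e_\chi(H)\leqslant\ord_Hb_\chi$.

\subsection{Poles of the integrals}
The next lemma is Bernstein's method of analytic continuation \cite{B}, with the orders of poles recorded.

\begin{lemma}\label{poles}
Let $\chi$ be regular and $\psi\in C^\infty(K)$. The function $Z(\la)=\int_K\psi|f|^{2\la}dk$ extends meromorphically to $\cf^*$. The order of its pole along $H$ is at most $\sum_{j\geqslant0}e_\chi(H+j\chi)$.
\end{lemma}
\begin{proof}
Let $G=KAN$ be the Iwasawa decomposition, so that $f_i(kan)=f_i(k)a^{\varpi_i}$. Choose a non-zero function $\tau\geqslant0$ in $C_c^\infty(AN)$, and put $\Psi(kan)=\psi(k)\tau(an)$. Then
$$
\int_G\Psi|f|^{2\la}dg=T(\la)Z(\la),
$$
where $T$ is entire and positive at real $\la$. Since $H$ has real points, $T$ does not vanish identically on $H$. So it suffices to study the integral over $G$.

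For $j\geqslant0$ choose $c_j\in\Bc_\chi$ with $\ord_{H+j\chi}c_j=e_\chi(H+j\chi)$, and choose $Q_j\in\Dc[\la]$ with $Q_j(\la)f^{\la+\chi}=c_j(\la)f^\la$. Holomorphic differential operators commute with $\bar f^\la$. Hence, for large $\mathrm{Re}\,\la_i$,
$$
c_j(\la+j\chi)\,f^{j\chi}|f|^{2\la}=Q_j(\la+j\chi)\bigl(f^{(j+1)\chi}|f|^{2\la}\bigr).
$$
Integrating by parts $n$ times, we obtain
$$
\prod_{j=0}^{n-1}c_j(\la+j\chi)\int_G\Psi|f|^{2\la}dg=\int_G\Psi_n\,f^{n\chi}|f|^{2\la}dg ,
$$
where $\Psi_n$ is a polynomial in $\la$ with coefficients in $C_c^\infty(G)$. The right-hand side is holomorphic for $2\,\mathrm{Re}\,\la_i+n\chi_i>0$. These domains exhaust $\cf^*$, because $\chi$ is regular.
\end{proof}

\begin{corollary}\label{lower}
If $\chi$ is regular, then $m(H)\leqslant\sum_{j\in\Z}e_\chi(H+j\chi)$ for every $H$.
\end{corollary}
\begin{proof}
By Lemma \ref{exhaust}, every matrix entry of $S_\mu^{-1}$ is a linear combination of the functions from Proposition \ref{integral} for the module $V_{k\chi}$ with large $k$. Each of them is $d(\mu)Z(\mu-k\chi)$, with $Z$ as in Lemma \ref{poles}. The factor $d$ is a polynomial, so it cannot raise the order of a pole.
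\end{proof}

\subsection{The generator of $\Bc_\chi$}
\begin{thm}\label{main}
For every $\chi\in\La^+$, the ideal $\Bc_\chi$ is generated by
$$
b_\chi=\prod_H\ell_H^{\,m(H+\chi)-m(H)} .
$$
The product is over resonance hyperplanes. Here $m(H)=a(H)-z(H)$, with $a$ and $z$ given by (\ref{az}), if $H$ is positive, and $m(H)=0$ otherwise.
\end{thm}
\begin{proof}
In view of Proposition \ref{upper}, Corollary \ref{order} and Proposition \ref{closed}, we only need to show that $b_\chi$ divides every element of $\Bc_\chi$.

Suppose first that $\chi$ is regular. Fix $H$ and take $n$ large. Then $m(H-n\chi)=0$ by (\ref{m}). Applying Corollary \ref{lower} to $H+n\chi$, we get
$$
m(H+n\chi)\leqslant\sum_{j\in\Z}e_\chi(H+j\chi)\leqslant\sum_{j\in\Z}\ord_{H+j\chi}b_\chi=m(H+n\chi).
$$
The last sum telescopes by Corollary \ref{order}. The middle inequality holds term by term, so each term is an equality. Thus $e_\chi(H)=\ord_Hb_\chi$ for all $H$, as required.

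Now let $\chi$ be arbitrary and $b\in\Bc_\chi$. Choose a regular $\chi'$. Composing the two functional equations, we see that $b(\la)b_{\chi'}(\la+\chi)\in\Bc_{\chi+\chi'}$. By the regular case and Proposition \ref{mult}, this polynomial is divisible by $b_\chi(\la)b_{\chi'}(\la+\chi)$.
\end{proof}

When $P$ is a Borel subgroup, we have $D=1$, $\Rm_H=\{\al\}$, and $m(H)=1$ precisely when $n_\al\geqslant1$. The theorem then returns Kashiwara's formula \cite{K},
$$
b_\chi(\la)=\prod_{\al\in\Rm^+}\prod_{j=0}^{(\chi,\al^\vee)-1}\bigl((\la+\rho,\al^\vee)+j\bigr).
$$

Every non-zero dominant integral weight is regular for exactly one $P$. So the next result covers all highest weight matrix coefficients on $G$.

\begin{thm}\label{single}
If $\chi$ is regular, then the Bernstein--Sato polynomial of $f^\chi$ is proportional to $b_\chi(s\chi)$.
\end{thm}
\begin{proof}
Denote that polynomial by $b$. It divides $b_\chi(s\chi)$ by Proposition \ref{upper}. Put $\bar m(s)=\sum_{H\ni s\chi}m(H)$. By Corollary \ref{order}, $b_\chi(s\chi)$ vanishes at $s_0$ to order $\bar m(s_0+1)-\bar m(s_0)$. By (\ref{m}), $\bar m(s_0-n)=0$ for large $n$.

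By Proposition \ref{depth}, $\bar m(s_0)$ is the maximal order of a pole of $S^{-1}_{s\chi}$ at $s_0$. The proofs of Lemma \ref{poles} and Corollary \ref{lower} apply on the line $\la=s\chi$, with $b$ in place of all $c_j$ and with $\tau$ supported near the unit so that $T$ has no zero at the point in question. For large $n$ they give
$$
\bar m(s_0+n)\leqslant\sum_{j\in\Z}\ord_{s_0+j}\,b\leqslant\sum_{j\in\Z}\ord_{s_0+j}\,b_\chi(s\chi)=\bar m(s_0+n).
$$
Hence the two polynomials have the same order at every point.
\end{proof}

We can now prove the criterion conjectured by Gyoja, together with an explicit form of it.

\begin{corollary}\label{irred}
For any $\la\in\cf^*$, the following are equivalent:
\begin{itemize}
\item[i)] the module $M_\la$ is irreducible;
\item[ii)] for every $\chi\in\La^+$, the generator $b_\chi$ of $\Bc_\chi$ does not vanish at $\la-\chi$;
\item[iii)] $z(H)=a(H)$ for every positive resonance hyperplane $H$ through $\la$.
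\end{itemize}
\end{corollary}
\begin{proof}
The module $M_\la$ is reducible if and only if the determinant of $S$ on some weight space vanishes at $\la$. This happens if and only if $\la$ lies on a hyperplane with $m(H)>0$. So i) and iii) are equivalent by Proposition \ref{closed}.

Furthermore, $b_\chi(\la-\chi)=\dt_\chi(\la)$. The order $\ord_H\dt_\chi$ is at most $m(H)$, with equality once all $\chi_i$ are large. This proves the equivalence of i) and ii).
\end{proof}

\section{Application to maximal parabolic subgroups}
Suppose that $r=1$, so that $G/P$ has a single Schubert divisor. Let $b(s)$ be its Bernstein--Sato polynomial. Write $\la=s\varpi$ and $2\rho_\uf=N\varpi$. Assign to $\al\in\Rm_\uf$ its level $j_\al=(\varpi,\al^\vee)$ and its height $h_\al=(\rho,\al^\vee)$. Resonance hyperplanes are points $x\in\Q$, and (\ref{az}) reads
$$
a(x)=\sum_{\al:\ j_\al x\in\Z}D(s_\al\rho_\lf),\qquad z(x)=\#\{\al\in\Rm_\uf : \ j_\al x+h_\al=0\}.
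$$
In particular, $a(x)$ depends only on the denominator of $x$. Theorem \ref{main} and Corollary \ref{irred} take the following form.

\begin{corollary}
The multiplicity of $x$ as a root of $b$ equals $z(x)-z(x+1)$ if $x>-\frac N2$. It equals $a(x)-z(x+1)$ if $-\frac N2-1<x\leqslant-\frac N2$, and it is zero if $x\leqslant-\frac N2-1$. The module $M_{s\varpi}$ is irreducible if and only if $b(s-j)\neq0$ for all integers $j\geqslant1$.
\end{corollary}

We illustrate this with three examples, using the Bourbaki numbering of simple roots.

Let $G=G_2$ and $\varpi=\varpi_1$, so that $N=5$. The pairs $(j_\al,h_\al)$ are $(1,1)$, $(1,2)$, $(1,3)$, $(1,4)$, $(2,5)$. The corresponding values of $D(s_\al\rho_\lf)$ are $-\frac12,\frac12,\frac12,-\frac12,1$. Thus $a(x)=1$ for the denominators $1$ and $2$, and
$$
b(s)=(s+1)\bigl(s+\tfrac52\bigr).
$$
This agrees with a direct computation: $G/P$ is a five-dimensional quadric, and near its singular point the divisor is defined by a non-degenerate quadratic form in five variables.

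Let $G=G_2$ and $\varpi=\varpi_2$, so that $N=3$. The pairs are $(1,1)$, $(1,2)$, $(2,3)$, $(3,4)$, $(3,5)$, with the values $-\frac12,-\frac12,1,\frac12,\frac12$. Thus $a(x)=1$ for the denominators $1,2,3$, and
$$
b(s)=(s+1)\bigl(s+\tfrac43\bigr)\bigl(s+\tfrac32\bigr)\bigl(s+\tfrac53\bigr).
$$

Finally, let $G=F_4$ and $\varpi=\varpi_2$. Then $\dim G/P=20$ and $N=5$. The roots of $\Rm_\uf$ give the following data.
\begin{center}
\begin{tabular}{c|l|l}
level & heights & $D(s_\al\rho_\lf)$\\ \hline
$1$ & $1,2,2,3,3,4$ & $-\frac12,0,0,0,0,-\frac12$\\[2pt]
$2$ & $3,4,4,5,5,5,6,6,7$ & $0,0,0,1,1,1,0,0,0$\\[2pt]
$3$ & $7,8$ & $\frac12,\frac12$\\[2pt]
$4$ & $9,10,11$ & $0,1,0$
\end{tabular}
\end{center}
Hence $a(x)=4,4,1,1$ for the denominators $1,2,3,4$, respectively. To the right of $-\frac52$, the non-zero values of $z$ are $z(-2)=4$ and $z(-1)=z(-\frac32)=z(-\frac94)=z(-\frac73)=1$. We obtain
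$$
b(s)=(s+1)\bigl(s+\tfrac32\bigr)(s+2)^3\bigl(s+\tfrac94\bigr)\bigl(s+\tfrac73\bigr)\bigl(s+\tfrac52\bigr)^3\bigl(s+\tfrac83\bigr)\bigl(s+\tfrac{11}4\bigr).
$$

\begin{thebibliography}{99}
\bibitem[B]{B} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972), 273--285.

\bibitem[BM]{BM} J. Brian\c{c}on, H. Maynadier, \emph{\'Equations fonctionnelles g\'en\'eralis\'ees: transversalit\'e et principalit\'e de l'id\'eal de Bernstein--Sato}, J. Math. Kyoto Univ. \textbf{39} (1999), 215--232.

\bibitem[G]{G} A. Gyoja, \emph{Highest weight modules and $b$-functions of semi-invariants}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994), 353--400.

\bibitem[J]{J} J. C. Jantzen, \emph{Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren}, Math. Ann. \textbf{226} (1977), 53--65.

\bibitem[K]{K} M. Kashiwara, \emph{The universal Verma module and the $b$-function}, in: Algebraic groups and related topics, Adv. Stud. Pure Math. \textbf{6} (1985), 67--81.

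\bibitem[M]{M} A. Mudrov, \emph{Contravariant forms and extremal projectors}, arXiv preprint, 2019.

\bibitem[S]{S} S. Suga, \em{Highest weight modules associated with classical irreducible regular prehomogeneous vector spaces of commutative parabolic type}\em, Osaka J. Math. \textbf{28} (1991), 323--346.

\bibitem[V]{V} D. A. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. \textbf{120} (1984), 141--187.

\bibitem[W]{W} A. Wachi, \emph{Contravariant forms on generalized Verma modules and $b$-functions}, Hiroshima Math. J. \textbf{29} (1999), 193--225.
\end{thebibliography}

\end{document}
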